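# Cyclic quotient singularities and curves of genus one: the Lekili–Tevelev conjecture and the point modules of elliptic algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lekili and Tevelev conjectured that the deformation space of a cyclic quotient singularity with its toric boundary can be recovered from a single vector bundle on a nodal curve of genus one. We prove this for all cyclic quotient singularities, as an isomorphism of possibly nonreduced schemes. It follows from a general restriction theorem for rational surfaces whose singularities are absorbed by a finite-dimensional algebra. We then solve the analogous problem on a smooth elliptic curve. This determines the point scheme of the Feigin–Odesskii algebras $Q_{n,k}$: it is smooth, and it is a disjoint union of explicit varieties indexed by the P-resolutions of $\frac1n(1,k)$.

## 1. Introduction

We work over $\mathbb C$. Deformation spaces are formal, and $\hom$ denotes $\dim\operatorname{Hom}$.

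### 1.1. The conjecture

Let $X$ be the singularity $\frac1r(1,a)$ and $D\subset X$ the image of the coordinate axes. Lekili and Tevelev [LT] compactify this germ to a pair $(W,E)$. Here $W$ is a projective rational surface with one singular point $P$. The anticanonical divisor $E$ is a cycle of two rational curves, meeting at $P$ and at a smooth point $Q$. The surface carries the Kawamata bundle $F$ of rank $r$, and $R=\operatorname{End}F$ is the local $r$-dimensional Kalck–Karmazyn algebra [KK, KKS].

Let $\mathscr E$ be the deformation of $E$ over $B=\mathbb C[[s]]$ that smooths $P$ versally and keeps the node $Q$. The miniversal deformation space of $V=F|_E$ on $\mathscr E$ is $\operatorname{Spf}B[[t_0,\dots,t_{r-1}]]$. Let $\operatorname{Def}^0$ be the closed subscheme over which all endomorphisms of $V$ survive. Its equations are computed in [LT, Cor. 3.5] by counting polygons on a punctured torus.

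Conjecture 1.9 of [LT] says that restriction identifies the deformation space of the surface pair with $\operatorname{Def}^0$. Two normalizations are needed to read it literally. First, $W$ has equisingular moduli, whose number can be increased by blowing up points of $E$ without changing $\operatorname{Def}^0$. These must be discarded. Second, $V$ can be twisted by line bundles. The examples in [LT] accordingly use the deformation space of the singularity and set $t_0=0$.

Lekili and Tevelev verified the conjecture for $r\le32$ and compared the two sides for $\frac1r(1,1)$. They also located the $\mathbb Q$-Gorenstein smoothing of a Wahl singularity inside $\operatorname{Def}^0$. Earlier, Kawamata [Ka] and Tevelev–Urzúa [TU] described the deformations of $R$ induced by general smoothings. For the components of the geometric deformation spaces, see [KSB] and, for pairs, [Ko].

Let $S$ be the base of the miniversal flat deformation of the germ $(X,D)$. Let $Z$ be the base of the miniversal deformation of $W$ containing $\mathscr E$, as defined in §1.2. Let $\operatorname{Pic}\cong\operatorname{Spf}B[[u]]$ be the deformation space of the trivial line bundle on $\mathscr E$.

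**Theorem A.** *For all coprime $0<a<r$ the following hold.*

1. *The restriction maps $Z\to S$ and $Z\to\operatorname{Def}^0$ are smooth. The second has relative dimension $\rho(W)-1$.*
2. *Choose any section of $Z\to S$, and let $\mathcal F$ be the resulting deformation of $F$ over $S$. The family $\mathcal F|_{\mathscr E}\otimes L$ defines an isomorphism*
$$S\times_B\operatorname{Pic}\xrightarrow{\ \sim\ }\operatorname{Def}^0 .$$

Thus the equations of [LT], on a slice transverse to twisting, are equations for $S$, nilpotents included. The spaces $S$, $Z$ and $\operatorname{Def}^0$ have the same number of irreducible components. Every deformation of $R$ parametrized by $\operatorname{Def}^0$ comes from a deformation of the surface.

### 1.2. A general restriction theorem

Now let $W$ be any normal projective rational surface with rational singularities, and let $\pi:\widetilde W\to W$ be its minimal resolution. Let $E$ be any effective anticanonical Weil divisor, possibly nonreduced. Its ideal sheaf is $I\cong\omega_W$.

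Let $F$ be a vector bundle on $W$, and put $R=\operatorname{End}F$ and $V=F|_E$. We say that $F$ *absorbs the singularities* if there is a semiorthogonal decomposition
$$D^b(W)=\langle\mathcal A,\mathcal B\rangle,\qquad \mathcal B\subset\operatorname{Perf}W,$$
with an equivalence $\mathcal A\simeq D^b(\operatorname{mod}R)$ taking $F$ to $R$. Then $\operatorname{Ext}^{>0}(F,F)=0$, so $F$ extends uniquely to every infinitesimal deformation of $W$.

Let $\mathscr E$ be any flat formal deformation of $E$ over a complete noetherian local $\mathbb C$-algebra $B$ with residue field $\mathbb C$. For an Artin local $B$-algebra $A$ with residue field $\mathbb C$, consider the following sets of isomorphism classes.

- $\mathbf W(A)$ consists of flat deformations $\mathcal W$ of $W$ over $A$, with an embedding $\mathscr E_A\hookrightarrow\mathcal W$ extending $E\subset W$.
- $\mathbf V^0(A)$ consists of deformations $\mathcal V$ of $V$ on $\mathscr E_A$ such that $\operatorname{End}\mathcal V\to\operatorname{End}V$ is surjective.

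The first functor has a hull $Z$ by Schlessinger's criterion [Sc]. For the second, represent $R\Gamma(\mathcal End\,\mathcal V)$, compatibly with base change, by a matrix over $A$ that vanishes modulo $\mathfrak m_A$. By Nakayama's lemma, $\mathcal V$ lies in $\mathbf V^0(A)$ exactly when this matrix is zero. Its entries therefore cut out a hull $\operatorname{Def}^0$ of $\mathbf V^0$ inside the miniversal deformation space of $V$. This is the scheme structure used in [LT].

**Theorem B.** *Suppose that $F$ absorbs the singularities of $W$. Suppose also that the first Chern classes of its pairwise nonisomorphic indecomposable summands are linearly independent in $H^2(\widetilde W,\mathbb C)$. Then the morphism*
$$\mathbf W\to\mathbf V^0,\qquad \mathcal W\mapsto\mathcal F|_{\mathscr E},$$
*is smooth.*

### 1.3. Point modules of elliptic algebras

The bundles in the Lekili–Tevelev locus satisfy $\dim\operatorname{End}=\operatorname{rank}$. On a smooth elliptic curve, the same condition governs a problem in noncommutative algebra.

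Let $C=\mathbb C/\Lambda$ be an elliptic curve, let $0<k<n$ be coprime, and let $\tau\in\mathbb C$ satisfy $n\tau\notin\Lambda$. The Feigin–Odesskii algebra $Q_{n,k}(C,\tau)$ [FO1, CKS] has generators $x_i$, $i\in\mathbb Z/n$, and relations
$$\sum_{l\in\mathbb Z/n}\frac{\theta_{j-i+(k-1)l}(0)}{\theta_{j-i-l}(-\tau)\,\theta_{kl}(\tau)}\;x_{j-l}\,x_{i+l}=0\qquad(i,j\in\mathbb Z/n).\tag{1}$$
The theta functions are recalled in §6. Viewed as bilinear forms, the relations cut out a subscheme $\Gamma\subset\mathbb P^{n-1}\times\mathbb P^{n-1}$. Point modules correspond to infinite sequences of points whose consecutive pairs lie in $\Gamma$ [ATV].

For $k=1$ the point modules were classified in [ATV, SS, Sm]. For general $k$, Feigin and Odesskii constructed one family of them, the *characteristic variety*. Chirvasitu, Kanda and Smith [CKS] identified it as a finite quotient of $C^g$, where $g$ is the length of the Hirzebruch–Jung fraction of $n/k$. Four further points were known for $Q_{4,1}$ [SS], and four further lines for $Q_{8,3}$ [CKS]. The introduction of [CKS] records that for $k>1$ the point variety is not known in general, and is not even known to be an algebraic variety.

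Let $0<k'<n$ satisfy $kk'\equiv1\pmod n$, and write $\langle v,v'\rangle=\det(v,v')$ on $\mathbb Z^2$. The singularity $\frac1n(1,k)$ is given by the cone spanned by $(0,1)$ and $(n,-k')$. A *P-resolution* is a partial resolution with only T-singularities and relatively ample canonical class. P-resolutions index the components of the deformation space of the singularity [KSB].

All P-resolutions of this singularity are toric [KSB, Al]. A cone is of type T exactly when the lattice height of the segment joining its primitive generators divides the lattice length of that segment. Ampleness is strict convexity of the chain of segments. So a P-resolution $Y$ is a sequence $v_0=(0,1),v_1,\dots,v_m=(n,-k')$ with
$$v_i-v_{i-1}=d_ih_ie_i,\qquad h_i=\langle e_i,v_{i-1}\rangle>0,\qquad d_i\in\mathbb Z_{>0},\tag{2}$$
where the $e_i$ are primitive, with positive first coordinates and strictly increasing slopes. Each $v_i$ is automatically primitive, being the image of $v_{i-1}$ under a transvection. Put
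$$\Pi_Y=\Big\{(Z_1,\dots,Z_m)\in\prod_i\operatorname{Sym}^{d_i}C\ :\ \sum_i h_i\operatorname{sum}(Z_i)=0\Big\}.$$
This is smooth and projective of dimension $\sum d_i-1$, with $\gcd(h_1,\dots,h_m)^2$ connected components. Let $\sigma$ be the automorphism of $\Pi_Y$ that translates each $Z_i$ by $\langle e_i,v_m-v_0\rangle\tau$.

**Theorem C.** *There is a closed embedding $\Pi=\bigsqcup_Y\Pi_Y\hookrightarrow\mathbb P^{n-1}$, independent of $\tau$, where $Y$ runs over the P-resolutions of $\frac1n(1,k)$. The scheme $\Gamma$ is the graph of $\sigma:\Pi\to\Pi$. In particular, $\Pi$ is the point scheme of $Q_{n,k}(C,\tau)$.*

For example:

| $(n,k)$ | point scheme |
|---|---|
| $(4,1)$ | $C$ and 4 points |
| $(8,3)$ | $C^2$ and 4 copies of $\mathbb P^1$ |
| $(9,2)$ | $\operatorname{Sym}^2C$ and 9 points |
| $(19,7)$ | $(C\times\operatorname{Sym}^2C)\sqcup C^2\sqcup C$ |

The four exceptional point modules of the Sklyanin algebra thus correspond to the second component in Pinkham's example $\frac14(1,1)$.

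The P-resolution with only Du Val singularities contributes an irreducible variety of dimension $g$. Hence **the characteristic variety gives all point modules if and only if the deformation space of $\frac1n(1,k)$ is irreducible.**

### 1.4. Sources of the methods

For Theorem B we express the obstruction as a residue functional and show, using Hochschild homology, that endomorphisms of $F$ detect it. Pairing obstructions with traces is the idea behind semiregularity maps [BF]. Recovering a surface from a bundle on an anticanonical curve is familiar for del Pezzo surfaces [FMW].

The proof of Theorem C is independent of the other two. It uses the link between elliptic algebras and vector bundles found in [FO2], and Polishchuk's residue-and-evaluation construction of elliptic $R$-matrices [P1].

## 2. Sections of the Atiyah extension

In §§2–3 we assume the hypotheses of Theorem B. Write $\Omega=\Omega^1_W$ for the Kähler differentials, torsion included.

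A *derivation of $(\mathcal O_W,F)$* into an $\mathcal O_W$-module $G$ is a pair $(\delta,\Delta)$. Here $\delta:\mathcal O_W\to G$ is a $\mathbb C$-derivation, and $\Delta:F\to F\otimes G$ is additive with $\Delta(fx)=f\Delta x+x\otimes\delta f$. Such pairs are the homomorphisms $\mathcal P\to G$ from a coherent sheaf
$$0\to\Omega\to\mathcal P\to\mathcal End\,F\to0.\tag{3}$$

Explicitly, a local connection $\nabla$ splits (3), and the splittings are related by
$$(\eta,a)_\nabla=(\eta-\operatorname{tr}(\vartheta a),a)_{\nabla+\vartheta}.$$
The pair $(\delta,\nabla_\delta+\phi)$ sends $(\eta,a)_\nabla$ to $\delta(\eta)-\operatorname{tr}(a\phi)$.

For local endomorphisms $a,b$ of $F$, the section
$$a\,db:=(\operatorname{tr}(a\nabla b),[a,b])_\nabla$$
of $\mathcal P$ does not depend on $\nabla$, and
$$(\delta,\Delta)(a\,db)=\operatorname{tr}(a[\Delta,b]).\tag{4}$$

Let $c:R\to H^1(W,\Omega)$ be the connecting map of (3). For an idempotent $e$, the class $c(e)$ is $c_1(eF)$, up to a universal nonzero factor. Let $\mathfrak r$ be the image of the radical of $R$ in $R/[R,R]$, and put
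$$N=\ker\big(H^1(W,\Omega)\to H^1(\widetilde W,\Omega^1_{\widetilde W})\big).$$

**Proposition 2.1.**

(a) *The map $c$ induces an injection $R/[R,R]\to H^1(W,\Omega)$, which maps $\mathfrak r$ onto $N$.*

(b) *The sections $a\,db$ with $a,b\in R$ span $H^0(W,\mathcal P)$.*

*Proof.* We use two standard facts. Hochschild homology of dg categories is Morita invariant and additive under semiorthogonal decompositions [Ke1]. For a quasi-compact separated scheme, the Hochschild homology of $\operatorname{Perf}$ is naturally the hypercohomology of the sheafified Hochschild complex [Ke2]. Write $HH_*(W)=HH_*(\operatorname{Perf}W)$.

*Step 1: additivity.* The $\mathcal A$-component of a perfect complex is perfect, since its $\mathcal B$-component is. It therefore has bounded Ext groups into the objects corresponding to simple $R$-modules. Its minimal projective resolution is thus bounded. Hence $\operatorname{Perf}W=\langle\operatorname{thick}F,\mathcal B\rangle$, and
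$$HH_*(W)=HH_*(R)\oplus HH_*(\mathcal B).$$

Since the singularities are rational, $\pi^*$ is fully faithful. Its restriction to $\mathcal B$ has a right adjoint, namely $R\pi_*$ followed by the projection to $\mathcal B$. So
$$D^b(\widetilde W)=\langle(\pi^*\mathcal B)^\perp,\pi^*\mathcal B\rangle,$$
and $\pi^*F$ lies in the first factor. It follows that the kernel of $\pi^*:HH_*(W)\to HH_*(\widetilde W)$ is contained in $HH_*(R)$. As $\widetilde W$ is a smooth rational surface, $HH_1(\widetilde W)=0$. Therefore
$$HH_1(W)=HH_1(R).\tag{5}$$

*Step 2: comparison with forms.* Let $\mathcal C$ be the sheafified Hochschild complex of the sheaf of $\mathbb C$-algebras $\mathcal End\,F$. Morita invariance on affine open sets gives $HH_i(W)=\mathbb H^{-i}(W,\mathcal C)$. The map from $HH_*(R)$ is the evident map on chains.

The homology sheaves of $\mathcal C$ satisfy $\mathcal H_0=\mathcal O_W$ and $\mathcal H_1=\Omega$, and $\mathcal H_2=\Omega^2$ on the smooth locus. The identification of $\mathcal H_1$ is the generalized trace $\sum a\otimes b\mapsto\sum\operatorname{tr}(a\nabla b)$ [Lo, §§1.1–1.2].

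The identity in degree zero and $a\otimes b\mapsto a\,db$ in degree one define a map of complexes
$$\gamma:\mathcal C\to[\mathcal P\to\mathcal End\,F]\simeq\Omega[1].$$
It induces the above identification on $\mathcal H_1$. It sends the class of $a\in R$ to $\pm c(a)$, and a Hochschild cycle $\sum a\otimes b$ of $R$ to $\sum a\,db\in H^0(\Omega)$.

Compare the spectral sequence $H^p(W,\mathcal H_q)\Rightarrow HH_{q-p}(W)$ with the one for $\widetilde W$. Only $p=0,1,2$ occur. The map
$$H^2(W,\mathcal H_2)\to H^2(\widetilde W,\omega_{\widetilde W})\tag{6}$$
is bijective. Indeed, $\mathcal H_2\to\pi_*\omega_{\widetilde W}$ is an isomorphism off a finite set, and $R^1\pi_*\omega_{\widetilde W}=0$ by Grauert–Riemenschneider vanishing. Since $H^0(\Omega^1_{\widetilde W})=0$, the differential $H^0(\mathcal H_1)\to H^2(\mathcal H_2)$ vanishes. Consequently
$$\gamma:HH_1(W)\to H^0(W,\Omega)\quad\text{is surjective.}\tag{7}$$

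It also follows that the kernel of $HH_0(W)\to H^0(\mathcal O_W)$ is an extension of $H^1(\Omega)$ by $H^2(\mathcal H_2)$. The same holds on $\widetilde W$. By (6) and the snake lemma,
$$\gamma:\ker\big(HH_0(W)\to HH_0(\widetilde W)\big)\xrightarrow{\ \sim\ }N.\tag{8}$$

*Step 3: the kernel in (8) is $\mathfrak r$.* The smooth rational surface $\widetilde W$ has a full exceptional collection $G_1,\dots,G_l$. The functors $\operatorname{RHom}(G_j,-)$ give an isomorphism $HH_0(\widetilde W)\to\mathbb C^l$, because their matrix on the basis $[\operatorname{id}_{G_i}]$ is unitriangular. The class of $\pi^*a$ goes to its supertraces on the spaces $\operatorname{Ext}^*(G_j,\pi^*F)$. These vanish if $a$ is nilpotent. So $\mathfrak r$ lies in the kernel in (8), and $c(\mathfrak r)\subset N$.

The space $R/[R,R]$ is spanned by $\mathfrak r$ and by idempotents $e_i$, one for each isomorphism class of indecomposable summands. By hypothesis the $c(e_i)$ are linearly independent modulo $N$. The kernel in (8) lies in $R/[R,R]$ by Step 1, so it equals $\mathfrak r$. This proves (a).

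A global section of $\mathcal P$ maps to $\ker c=[R,R]$. After subtracting a sum of sections $a\,db$, it lies in $H^0(\Omega)$. By (5) and (7), it is then itself such a sum. This proves (b). ∎

## 3. Proof of Theorem B

By Serre duality, $H^i(W,\mathcal End\,F\otimes I)$ vanishes for $i=0,1$ and equals $R^*$ for $i=2$. The restriction sequence gives isomorphisms of $R$-bimodules
$$\operatorname{End}V=R,\qquad \operatorname{Ext}^1(V,V)\cong H^2(W,\mathcal End\,F\otimes I)=R^*.\tag{9}$$

For $\mathcal W\in\mathbf W(A)$, the ideal of $\mathscr E_A$ is flat with special fibre $I$. The same vanishing gives $\operatorname{End}\mathcal F=\operatorname{End}(\mathcal F|_{\mathscr E_A})$. This algebra surjects onto $R$, since $\operatorname{Ext}^1(F,F)=0$. So the morphism $\mathbf W\to\mathbf V^0$ is defined.

Let $A'\to A$ be a small extension with kernel $\mathbb C\epsilon$. Suppose we are given $\mathcal W\in\mathbf W(A)$ and $\mathcal V'\in\mathbf V^0(A')$, with an identification $\mathcal V'|_A=\mathcal V:=\mathcal F|_{\mathscr E_A}$. Form the sheaves
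$$\widehat{\mathcal O}=\mathcal O_{\mathcal W}\times_{\mathcal O_{\mathscr E_A}}\mathcal O_{\mathscr E_{A'}},\qquad \widehat F=\mathcal F\times_{\mathcal V}\mathcal V'$$
on $W$. Lifting local bases shows that $\widehat F$ is locally free over $\widehat{\mathcal O}$. The kernel of $\widehat{\mathcal O}\to\mathcal O_{\mathcal W}$ is $\epsilon\widehat{\mathcal O}\cong\mathcal O_E$. In particular, $(\widehat{\mathcal O},\widehat F)$ reduces to $(\mathcal O_W,F)$ modulo $\mathfrak m_{A'}$.

A *solution* over an open subset of $W$ consists of:

- a flat lift $\mathcal O'$ of $\mathcal O_{\mathcal W}$ to $A'$, with a compatible surjection $\mathcal O'\to\widehat{\mathcal O}$;
- a locally free $\mathcal O'$-module $\mathcal F'$ lifting $\widehat F$.

We must find a solution over all of $W$. For any solution, the surjections
$$\mathcal O'\to\widehat{\mathcal O},\qquad\mathcal F'\to\widehat F,\qquad\mathcal End\,\mathcal F'\to\mathcal End\,\widehat F\tag{10}$$
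have kernels $I$, $F\otimes I$ and $\mathcal End\,F\otimes I$, embedded by multiplication by $\epsilon$. The automorphism sheaf of a solution is therefore $\mathcal Hom(\mathcal P,I)$.

**Step 1: a solution off finitely many points.** Let $\Sigma$ be a nonempty finite set containing the singular points, and let $j:U=W\setminus\Sigma\to W$ be the inclusion.

Solutions exist locally on $U$. Indeed, a smooth affine $A$-scheme lifts to $A'$, and the embedding of the curve lifts by smoothness. The same lifting property shows that any two solutions are locally isomorphic.

The obstruction to gluing lies in $H^2(U,\mathcal Hom(\mathcal P,I))$. This group is zero by Lichtenbaum's theorem that top coherent cohomology vanishes on a nonproper variety [Kl]. Fix a solution over $U$.

**Step 2: its polar parts.** For $P\in\Sigma$ put $H_P=(R^1j_*I)_P=H^2_P(I)$. Restrict sections to a punctured neighbourhood of $P$ and apply the connecting maps of (10). This gives
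$$\widehat{\mathcal O}_P\to H_P,\qquad \widehat F_P\to F_P\otimes H_P,\qquad(\mathcal End\,\widehat F)_P\to(\mathcal End\,F)_P\otimes H_P .$$
Each map sends a section to the Čech class of the differences of its local lifts. Hence the maps are $A'$-linear and satisfy the Leibniz rule for all products and actions.

Their targets are killed by $\mathfrak m_{A'}$, so they factor through $\mathcal O_{W,P}$, $F_P$ and $(\mathcal End\,F)_P$. The first two form a derivation $(\delta_P,\Delta_P)$, and the third is $b\mapsto[\Delta_P,b]$. We obtain an element
$$o=(\delta_P,\Delta_P)_P\in\bigoplus_{P\in\Sigma}\operatorname{Hom}(\mathcal P_P,H_P)=\operatorname{Ext}^2_\Sigma(\mathcal P,I).$$
The equality holds because $I\cong\omega_W$ has depth two, so its local cohomology is concentrated in degree two.

Consider the exact sequence
$$H^1(U,\mathcal Hom(\mathcal P,I))=\operatorname{Ext}^1_U(\mathcal P,I)\xrightarrow{\ \partial\ }\operatorname{Ext}^2_\Sigma(\mathcal P,I)\to\operatorname{Ext}^2_W(\mathcal P,I).\tag{11}$$
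By the Čech description, regluing the solution along a cocycle $\xi$ changes $o$ by $\pm\partial\xi$.

**Step 3: the residues vanish.** Serre duality identifies the last term of (11) with $\operatorname{Hom}(H^0(W,\mathcal P),H^2(W,I))$. The image of $o$ is the functional that applies $o$ to a section and then applies
$$\operatorname{Res}:H^2_\Sigma(I)\to H^2(W,I).$$
We claim that this functional is zero. By Proposition 2.1(b) and (4), it suffices to show that
$$\operatorname{Res}\big((\operatorname{tr}(a[\Delta_P,b]))_{P\in\Sigma}\big)=0\qquad\text{for all }a,b\in R.\tag{12}$$

Here we use the hypothesis $\mathcal V'\in\mathbf V^0(A')$. The endomorphism $b$ lifts to $\mathcal V'$. Since $\operatorname{End}\mathcal V=\operatorname{End}\mathcal F$, it lifts to a global section $\widehat b$ of $\mathcal End\,\widehat F$.

The third surjection in (10) assigns to $\widehat b|_U$ a connecting class $\beta\in H^1(U,\mathcal End\,F\otimes I)$, whose germ at $P$ is $[\Delta_P,b]$. So the argument of $\operatorname{Res}$ in (12) is the image of $\operatorname{tr}(a\beta)\in H^1(U,I)$. The composite
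$$H^1(U,I)\to H^2_\Sigma(I)\to H^2(W,I)$$
is zero, which proves (12).

By (11), we may now reglue the solution so that $o=0$.

**Step 4: extension across $\Sigma$.** Put
$$\mathcal O''=j_*\mathcal O'\times_{j_*(\widehat{\mathcal O}|_U)}\widehat{\mathcal O},\qquad \mathcal F''=j_*\mathcal F'\times_{j_*(\widehat F|_U)}\widehat F .$$
Since $j_*(I|_U)=I$ and $o=0$, we have exact sequences
$$0\to I\to\mathcal O''\to\widehat{\mathcal O}\to0,\qquad0\to F\otimes I\to\mathcal F''\to\widehat F\to0.$$

The kernel $J$ of $\mathcal O''\to\mathcal O_{\mathcal W}$ is thus an extension of $\mathcal O_E$ by $I$. Multiplication by $\epsilon$ induces a map $\mathcal O_W\to J$, which is the identity on $I$ and on $\mathcal O_E$. It is therefore an isomorphism. By the local flatness criterion, $\mathcal O''$ defines a flat lift of $\mathcal W$. This lift contains $\mathscr E_{A'}$.

A lift of a local basis of $\widehat F$ is a basis of $\mathcal F''$, by the five lemma. So $(\mathcal O'',\mathcal F'')$ is a solution over $W$. ∎

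## 4. Proof of Theorem A

Return to the situation of §1.1. The Kawamata bundle absorbs the singularity. The decomposition and the equivalence are constructed in [KKS, §§2–3 and Prop. 6.7], and $\mathcal B\subset\operatorname{Perf}W$ follows from [KKS, Lemma 2.5]; see also [TU, §1].

The bundle $F$ is indecomposable because $R$ is local. It is an iterated self-extension of the ideal sheaf of a component of $E$, so $c_1(F)$ is numerically nonzero. Theorem B shows that $Z\to\operatorname{Def}^0$ is smooth. It remains to compare $Z$ with $S$.

**The local functor.** Represent the germ by an affine neighbourhood $X\subset W\setminus\{Q\}$ of $P$, with $D=E\cap X$. This does not change the deformation space, since $X$ and $D$ are smooth away from $P$. Define $\mathbf X$ in the same way as $\mathbf W$, with $X$ in place of $W$.

A hull of $\mathbf X$ is also a hull for flat deformations of the pair $(X,D)$. Indeed, the forgetful map is smooth, because $\mathscr E$ restricts to a miniversal deformation of $D$. An element in the kernel of its tangent map has $s=0$. It is therefore the trivial deformation, with the embedding of $D$ changed by a vector field on $D$.

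Every such vector field extends to $X$. It suffices to check this on completions, and at $P$ the vector fields on $D$ are generated by the two torus fields. So the tangent map is injective, and we may take $S$ to be the hull of $\mathbf X$.

**Smoothness of $Z\to S$.** For quotient singularities, $\Omega^{**}=\pi_*\Omega^1_{\widetilde W}$ and Hodge decomposition holds with reflexive forms [St, §1]. Thus $H^0(\Omega^{**})=0$ and $h^1(\Omega^{**})=\rho(W)$.

Put $\mathcal T=\mathcal Hom(\Omega,I)$. The sheaf $\Omega^{**}$ is Cohen–Macaulay, so
$$H^i(W,\mathcal T)=\operatorname{Ext}^i(\Omega^{**},\omega_W)=H^{2-i}(W,\Omega^{**})^*.\tag{13}$$
A lift over $X$ can be glued to the locally unique lifts over the smooth locus, because the obstruction lies in $H^2(\mathcal T)=0$. Hence $Z\to S$ is smooth.

**Tangent spaces.** All tangent spaces below are relative to $B$.

An element of $\mathbf W(\mathbb C[\epsilon])$ is the same as a square-zero extension of $\mathcal O_W$ by $I$: take the preimage of $\mathcal O_E\subset\mathcal O_E[\epsilon]$. As $W$ is reduced and $I$ is torsion-free,
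$$T_Z=\operatorname{Ext}^1(\Omega,I)=H^1(W,\Omega)^*.$$

The kernel of $T_Z\to T_S$ is the space $K=H^1(\mathcal T)$ of locally trivial deformations. By (13), its inclusion in $T_Z$ is dual to $H^1(\Omega)\to H^1(\Omega^{**})$. By the Leray sequence, the kernel of the latter map is $N$. Therefore
$$K=N^\perp,\qquad\dim K=\rho(W),\qquad\dim T_S=\dim N.$$

An endomorphism $b$ survives in the first-order deformation $\xi\in\operatorname{Ext}^1(V,V)$ exactly when $b\xi=\xi b$. So (9) gives $T_{\operatorname{Def}^0}=(R/[R,R])^*$. Since $R$ is local, Proposition 2.1(a) yields
$$\dim T_{\operatorname{Def}^0}=\dim N+1=\dim T_S+1.\tag{14}$$
This gives the relative dimension $\rho(W)-1$ and proves part 1.

**The isomorphism.** Let $\kappa:T_Z\to T_{\operatorname{Def}^0}$ be the tangent map, which is surjective. We compute it on $K$.

Lift a cocycle $\xi_{\alpha\beta}$ of $\mathcal T$ to derivations $(\xi_{\alpha\beta},\Delta_{\alpha\beta})$ of $(\mathcal O_W,F)$ into $I$. Their coboundary $\zeta$ is a 2-cocycle of $\mathcal End\,F\otimes I$. It represents the Yoneda product of $\xi$ with (3), which is the functional $a\mapsto\pm\xi(c(a))$ on $R$.

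The deformation of $F$ is glued by $\Delta_{\alpha\beta}+\phi_{\alpha\beta}$, where $\phi$ is a cochain of $\mathcal End\,F$ with coboundary $-\zeta$. The $\Delta_{\alpha\beta}$ vanish on $E$, so $\kappa(\xi)=[\phi|_E]$. Under (9), this says
$$\kappa(\xi)(a)=\pm\,\xi(c(a)).$$

As $K=N^\perp$ and $c(\mathfrak r)=N$, the space $\kappa(K)$ lies in the line $\mathfrak r^\perp$. This line is spanned by $a\mapsto\operatorname{tr}a$. It is therefore $H^1(\mathcal O_E)\cdot\operatorname{id}_V$, the direction of twisting by line bundles.

Let $\Psi:Z\times_B\operatorname{Pic}\to\operatorname{Def}^0$ classify $\mathcal F|_{\mathscr E}\otimes L$. It is smooth, because $Z\to\mathbf V^0$ is smooth and twisting is an automorphism of $\mathbf V^0\times\operatorname{Pic}$.

Write $\mathcal O_Z=\mathcal O_S[[y_1,\dots,y_\rho]]$, with the chosen section given by $y=0$. Since $T_Z=T_S\oplus K$, the previous computation shows that $d\Psi$ is surjective on $T_S\oplus T_{\operatorname{Pic}}$. By (14), it is bijective there.

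Thus the $y_i$ are coordinates on the fibre of the smooth map $\Psi$, and
$$\mathcal O_{Z\times_B\operatorname{Pic}}=\mathcal O_{\operatorname{Def}^0}[[y_1,\dots,y_\rho]].$$
Setting $y=0$ proves part 2. ∎

## 5. Bundles with many endomorphisms on an elliptic curve

For a sheaf $G$ on $C$, write $[G]=(\operatorname{rk}G,\deg G)$. Then $\chi(G,G')=\langle[G],[G']\rangle$, and a skyscraper sheaf $\mathcal O_x$ has class $v_0=(0,1)$. We use the following parts of Atiyah's classification ([At]; see [P2, Ch. 14]).

- A simple bundle is stable. A stable bundle is determined by its rank and determinant.
- Every bundle is a direct sum $V=\bigoplus V_\mu$ of semistable bundles of distinct slopes $\mu$.
- If $T,T'$ are semistable and $\mu(T)<\mu(T')$, then $\operatorname{Hom}(T',T)=0=\operatorname{Ext}^1(T,T')$.
- For primitive $e=(\varrho,\delta)$ with $\varrho>0$, a Fourier–Mukai functor identifies torsion sheaves with semistable bundles whose class is a multiple of $e$.

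For an effective divisor $Z$, let $T_e(Z)$ be the image of $\mathcal O_Z$ under this functor. We normalize it so that $\det T_e([x])=\mathcal O([x]+(\delta-1)[0])$. The indecomposable bundles of this slope are the $T_e(a[x])$, which we call *blocks of length $a$ at $x$*. Two blocks of lengths $a,b$ have $\hom=\min(a,b)$ if they lie at the same point, and $\hom=0$ otherwise.

For a P-resolution $Y$ as in (2) and divisors $Z_i\in\operatorname{Sym}^{d_i}C$, put
$$V(Y,Z_\bullet)=\bigoplus_{i=1}^mT_{e_i}(Z_i)^{\oplus h_i}.$$
This bundle determines $Y$ and the $Z_i$.

**Proposition 5.1.** *Let $M,M'$ be stable bundles of class $(n,-k')$. Let $V\subset M$ and $V'\subset M'$ be subsheaves of colength one. Then $\hom(V,M')=n$. Moreover, $\hom(V,V')=n$ if and only if $V\cong V'\cong V(Y,Z_\bullet)$ for some $Y$ and $Z_\bullet$.*

*Proof.* By stability, all slopes of $V$ and $V'$ are less than $\mu(M)$. Hence $\operatorname{Ext}^1(V,M')=0$ and $\hom(V,M')=\chi(V,M')=n$.

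For a slope $\mu<\mu(M)$ with primitive vector $e$, put
$$h(\mu)=\langle e,[M/V_{>\mu}]\rangle=\langle e,\,v_0+[V_{<\mu}]\rangle .$$
This is positive, because $M/V_{>\mu}$ is a nonzero quotient of the stable bundle $M$. Define $h'(\mu)$ in the same way from $V'$.

Let $T$ be semistable of class $ae$. Riemann–Roch gives
$$\hom(T,M')-\hom(T,V')=a\,h'(\mu)-\hom(T,V'_\mu)\ \ge0,\tag{15}$$
$$\operatorname{rk}T-\hom(V,T)=a\,h(\mu)-\hom(V_\mu,T)\ \ge0.\tag{16}$$
The first inequality is clear. The second holds because $\operatorname{Hom}(M,T)=0$, so that $\operatorname{Hom}(V,T)$ injects into $\operatorname{Ext}^1(M/V,T)$, which has dimension $\operatorname{rk}T$.

Summing over blocks shows that the following are equivalent:

- $\hom(V,V')=n$;
- equality holds in (15) for every block of $V$;
- equality holds in (16) for every block of $V'$.

These conditions hold when $V\cong V'\cong V(Y,Z_\bullet)$, because then $h$ takes the value $h_i$ at the slope of $e_i$.

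Conversely, assume that they hold. Suppose that $V_\mu$ has a block of length $a$ at $x$, and let $b_1,\dots,b_l$ be the lengths of the blocks of $V'_\mu$ at $x$. Inequality (15) for $T_e([x])$ gives $l\le h'(\mu)$. Equality for $T_e(a[x])$ gives
$$\sum_j\min(a,b_j)=a\,h'(\mu).$$
Hence $l=h'(\mu)>0$ and every $b_j\ge a$.

Apply the same argument to (16), starting from any block of $V'_\mu$. It shows that $V_\mu$ has exactly $h(\mu)$ blocks at the same point, each at least as long. So all blocks of $V_\mu$ and $V'_\mu$ at a given point have the same length, and
$$V_\mu\cong T_e(Z)^{\oplus h(\mu)},\qquad V'_\mu\cong T_e(Z)^{\oplus h'(\mu)}$$
for a single divisor $Z$.

Since $h(\mu)$ depends only on $\mu$ and $V_{<\mu}$, induction on the slope gives $V\cong V'$. If $\mu_1<\dots<\mu_m$ are the slopes of $V$, the vectors $v_i=v_0+[V_{\le\mu_i}]$ satisfy (2). ∎

**Proposition 5.2.** *Let $M$ be stable of class $(n,-k')$, and let $x\in C$. If $\det V(Y,Z_\bullet)\cong(\det M)(-x)$, then there is exactly one subsheaf $V\subset M$ with $M/V\cong\mathcal O_x$ and $V\cong V(Y,Z_\bullet)$.*

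*Proof.* For such a subsheaf, Proposition 5.1 gives $\operatorname{Hom}(V,V)=\operatorname{Hom}(V,M)$. So $V$ contains every subsheaf of $M$ isomorphic to it. This proves uniqueness.

For existence, we construct simple sheaves $G_i$ of class $v_i$, starting with $G_0=\mathcal O_x$. Put $G=G_{i-1}$, $T=T_{e_i}(Z_i)$ and $h=h_i$.

The sheaf $G$ is either $\mathcal O_x$ or a stable bundle of slope greater than $\mu(T)$, since $h>0$. So $\operatorname{Hom}(G,-)$ vanishes and $\operatorname{Ext}^1(G,-)$ is exact on semistable bundles of slope $\mu(T)$.

For a block of length $a$, with endomorphism ring $\mathbb C[t]/t^a$, the resulting module has dimension $ah$. Its quotient by $t$ has dimension $h$. It is therefore free of rank $h$. Thus $\operatorname{Ext}^1(G,T)$ is free of rank $h$ over $\operatorname{End}T$.

A basis of this module defines an extension
$$0\to T^{\oplus h}\to G_i\to G\to0$$
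whose connecting map $\operatorname{Hom}(T^{\oplus h},T)\to\operatorname{Ext}^1(G,T)$ is bijective. Hence $\operatorname{Hom}(G_i,T)=0$.

The Serre dual of this map is the connecting map $\operatorname{Hom}(T,G)\to\operatorname{Ext}^1(T,T^{\oplus h})$. It is also bijective, so every map $T\to G_i$ lands in $T^{\oplus h}$.

An endomorphism of $G_i$ therefore preserves $T^{\oplus h}$ and induces a scalar on $G$. After subtracting that scalar, it factors through $T^{\oplus h}$ and so vanishes. Thus $G_i$ is simple. It has positive rank, and torsion splits off on a smooth curve, so it is a stable bundle.

The kernel of $G_m\to\mathcal O_x$ is an iterated extension of the bundles $T_{e_i}(Z_i)^{\oplus h_i}$, with the larger slopes as subobjects. These extensions split, so the kernel is $V(Y,Z_\bullet)$. Finally, $G_m$ and $M$ are stable with the same rank and determinant, so they are isomorphic. ∎

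## 6. Proof of Theorem C

Write $\Lambda=\mathbb Z+\mathbb Z\eta$ with $\operatorname{Im}\eta>0$, and put $\mathbf e(z)=\exp(2\pi iz)$. The theta functions $\theta_\alpha$, $\alpha\in\mathbb Z/n$, in (1) satisfy [CKS, §2]
$$\theta_\alpha(z+\tfrac1n)=\mathbf e(\tfrac\alpha n)\,\theta_\alpha(z),\qquad\theta_\alpha(z+\tfrac\eta n)=\lambda\,\mathbf e(-z)\,\theta_{\alpha+1}(z),\tag{17}$$
where $\lambda\neq0$ is independent of $\alpha$ and $z$. The zeros of $\theta_\alpha$ are simple and form the set $-\frac{\alpha\eta}n+\frac1n\mathbb Z+\eta\mathbb Z$.

### Step 1: the relations in terms of bundles

For $u\in\mathbb C$, let $M_u$ be the bundle whose sections are the vector functions $f=(f_\alpha)_{\alpha\in\mathbb Z/n}$ with
$$f_\alpha(w+1)=\mathbf e(-\tfrac\alpha n)f_\alpha(w),\qquad f_\alpha(w+\eta)=\mathbf e(\tfrac{k'w}n-u)\,f_{\alpha+k'}(w).$$
The two rules are compatible, and taking determinants gives $\deg M_u=-k'$. We have $M_u=M_0\otimes L_u$, where $L_u\cong\mathcal O([-u]-[0])$.

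Sections of $\mathcal Hom(M_0,M_u)$ are matrix functions with
$$\Phi_{\alpha\beta}(w+1)=\mathbf e(\tfrac{\beta-\alpha}n)\,\Phi_{\alpha\beta}(w),\qquad\Phi_{\alpha\beta}(w+\eta)=\mathbf e(-u)\,\Phi_{\alpha+k',\beta+k'}(w).\tag{18}$$
For $u=0$, a holomorphic solution is bounded, hence constant, hence scalar. So $M_0$ is simple, and all the $M_u$ are stable.

Put $M=M_0$ and $M'=M_{-\tau}$. For $p,q\in\mathbb P^{n-1}$, define subsheaves of colength one by
$$V_p=\Big\{f\in M:\sum p_\alpha f_\alpha(0)=0\Big\},\qquad V'_q=\Big\{f\in M':\sum q_\alpha f_\alpha(n\tau)=0\Big\}.$$
For $i\in\mathbb Z/n$, set
$$\Phi^i_{\alpha\beta}(w)=\frac{\theta_{k(\alpha-i)+\beta-\alpha}(w/n-\tau)}{\theta_{k(\alpha-i)}(w/n)\;\theta_{\beta-\alpha}(-\tau)}\;p_{\beta-\alpha+i}.$$

By (17), this matrix satisfies (18) with $u=-\tau$. Its poles are simple and lie on $\Lambda$. Its residue at $0$ has a single nonzero row, namely row $i$, which equals $np/\theta_0'(0)$.

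So the $\Phi^i$ are linearly independent holomorphic maps $V_p\to M'$. By Proposition 5.1, they form a basis of $\operatorname{Hom}(V_p,M')$. Substituting $\alpha=i+l$ gives
$$\sum_\alpha q_\alpha\Phi^i_{\alpha j}(n\tau)=\sum_l\frac{\theta_{j-i+(k-1)l}(0)}{\theta_{kl}(\tau)\,\theta_{j-i-l}(-\tau)}\;p_{j-l}\,q_{i+l}.$$
The right side is relation (1) evaluated at $(p,q)$. Since $V_p=M$ near $n\tau$, we conclude that
$$(p,q)\in\Gamma\iff\text{every }\Phi^i\text{ maps }V_p\text{ into }V'_q.\tag{19}$$
For closed points, this means $\hom(V_p,V'_q)=n$. The same formulas prove (19) for points over $\mathbb C[\epsilon]$.

### Step 2: the points of $\Gamma$

The condition $\det V(Y,Z_\bullet)\cong(\det M)(-[0])$ says that $\sum h_i\operatorname{sum}(Z_i)$ equals a fixed point of $C$. Translating $Z_1$ identifies this locus with $\Pi_Y$, compatibly with $\sigma$. We make this identification.

Proposition 5.2 gives an injection $\iota:\Pi\to\mathbb P^{n-1}$, characterized by
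$$V_{\iota(Y,Z_\bullet)}\cong V(Y,Z_\bullet).$$
It does not involve $\tau$.

The map $\iota$ is a morphism. Indeed, applying the Fourier–Mukai functors to the universal divisors puts the bundles $V=V(Y,Z_\bullet)$ in a family over $\Pi$. The spaces $\operatorname{Hom}(V,M)$ form a vector bundle, since $\operatorname{Ext}^1(V,M)=0$. The evaluation map
$$\operatorname{Hom}(V,M)\otimes V|_0\to M|_0$$
has constant rank $n-1$, and its image is the hyperplane defined by $\iota(Y,Z_\bullet)$.

Let $t_a$ denote translation by $a$. The defining multipliers give
$$t_{n\tau}^*V'_q\cong V_q\otimes L_{-(k'+1)\tau}.$$
So $V'_q\cong V_p$ if and only if $V_q\cong t_{n\tau}^*V_p\otimes L_{(k'+1)\tau}$.

This operation preserves the class and length of each block. By comparing determinants of stable bundles, we see that it translates a block with primitive class $e=(\varrho,\delta)$ by
$$-(n\delta+(k'+1)\varrho)\,\tau=\langle e,v_m-v_0\rangle\,\tau .$$
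Together with (19) and Proposition 5.1, this shows that
$$(\iota,\iota\sigma):\Pi\to\Gamma\tag{20}$$
is bijective on points. The images of the projective varieties $\Pi_Y$ are closed and disjoint. So $\Gamma$ has local dimension $\sum d_i-1$ along the image of $\Pi_Y$.

### Step 3: the scheme structure

Let $(p,q)\in\Gamma$. Identify both $V_p$ and $V'_q$ with $V=V(Y,Z_\bullet)$, and put $R=\operatorname{End}V$.

The algebra $R$ is block triangular, with diagonal blocks $\operatorname{Mat}_{h_i}(\mathcal O_{Z_i})$. The off-diagonal blocks consist of commutators. Hence
$$\dim R/[R,R]=\sum d_i .$$

A tangent vector $(\dot p,\dot q)$ to $\Gamma$ gives first-order deformations of $V_p$ and $V'_q$, with classes $\xi,\xi'\in\operatorname{Ext}^1(V,V)=R^*$. Up to sign, the map $\dot p\mapsto\xi$ is the composite
$$T_p\mathbb P^{n-1}\hookrightarrow\operatorname{Hom}(V,M/V)\to\operatorname{Ext}^1(V,V).$$
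It is injective, because $\operatorname{Hom}(V,V)=\operatorname{Hom}(V,M)$. Likewise $\dot q\mapsto\xi'$ is injective.

By (19) over $\mathbb C[\epsilon]$, every $b\in R$ lifts to a map between the two deformations. This means that $\xi'b=b\xi$ for all $b$. Taking $b=1$ gives $\xi'=\xi$, and then $\xi\in(R/[R,R])^*$.

Also $\xi(1)=\operatorname{tr}\xi=0$, because $\det V_p$ is constant in the family. Therefore
$$\dim T_{(p,q)}\Gamma\le\sum d_i-1,$$
and $\Gamma$ is smooth.

By Zariski's main theorem, the bijection (20) is an isomorphism. The first projection $\Gamma\to\mathbb P^{n-1}$ is injective on points. It is injective on tangent vectors too, since $\dot p=0$ forces $\xi'=\xi=0$. Hence $\iota$ is a closed embedding, and $\Gamma$ is the graph of $\sigma$. ∎

## References

- [Al] K. Altmann, *P-resolutions of cyclic quotients from the toric viewpoint*, arXiv:alg-geom/9602018.
- [At] M. Atiyah, *Vector bundles over an elliptic curve*, Proc. London Math. Soc. 7 (1957).
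- [ATV] M. Artin, J. Tate, M. Van den Bergh, *Some algebras associated to automorphisms of elliptic curves*, The Grothendieck Festschrift I, 1990.
- [BF] R.-O. Buchweitz, H. Flenner, *A semiregularity map for modules and applications to deformations*, Compositio Math. 137 (2003).
- [CKS] A. Chirvasitu, R. Kanda, S. P. Smith, *The characteristic variety for Feigin and Odesskii's elliptic algebras*, arXiv:1903.11798.
- [FMW] R. Friedman, J. Morgan, E. Witten, *Vector bundles and F theory*, Comm. Math. Phys. 187 (1997).
- [FO1] B. Feigin, A. Odesskii, *Sklyanin elliptic algebras*, Funct. Anal. Appl. 23 (1989).
- [FO2] B. Feigin, A. Odesskii, *Vector bundles on an elliptic curve and Sklyanin algebras*, Amer. Math. Soc. Transl. 185 (1998).
- [Ka] Y. Kawamata, *Semi-orthogonal decomposition and smoothing*, preprint, 2021.
- [Ke1] B. Keller, *On the cyclic homology of exact categories*, J. Pure Appl. Algebra 136 (1999).
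- [Ke2] B. Keller, *On the cyclic homology of ringed spaces and schemes*, Doc. Math. 3 (1998).
- [KK] M. Kalck, J. Karmazyn, *Noncommutative Knörrer type equivalences via noncommutative resolutions of singularities*, preprint, 2017.
- [KKS] J. Karmazyn, A. Kuznetsov, E. Shinder, *Derived categories of singular surfaces*, J. Eur. Math. Soc. 24 (2022), arXiv:1809.10628.
- [Kl] S. Kleiman, *On the vanishing of $H^n(X,F)$ for an $n$-dimensional variety*, Proc. Amer. Math. Soc. 18 (1967).
- [Ko] J. Kollár, *KSB smoothings of surface pairs*, arXiv:2306.14991.
- [KSB] J. Kollár, N. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).
- [Lo] J.-L. Loday, *Cyclic Homology*, Springer, 1992.
- [LT] Y. Lekili, J. Tevelev, *Deformations of Kalck–Karmazyn algebras via mirror symmetry*, arXiv:2412.09724.
- [P1] A. Polishchuk, *Classical Yang–Baxter equation and the $A_\infty$-constraint*, Adv. Math. 168 (2002).
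- [P2] A. Polishchuk, *Abelian Varieties, Theta Functions and the Fourier Transform*, Cambridge University Press, 2003.
- [Sc] M. Schlessinger, *Functors of Artin rings*, Trans. Amer. Math. Soc. 130 (1968).
- [Sm] S. P. Smith, *Point modules over Sklyanin algebras*, Math. Z. 215 (1994).
- [SS] S. P. Smith, J. T. Stafford, *Regularity of the four dimensional Sklyanin algebra*, Compositio Math. 83 (1992).
- [St] J. Steenbrink, *Mixed Hodge structure on the vanishing cohomology*, in Real and Complex Singularities (Oslo, 1976).
- [TU] J. Tevelev, G. Urzúa, *Categorical aspects of the Kollár–Shepherd-Barron correspondence*, arXiv:2204.13225.
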